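# Matching the Best Ensemble of Sparse Logistic Models in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

Ensembles of sparse and individually accurate logistic models predict well on strongly correlated data, but finding the best one is a combinatorial problem. We show that its predictive accuracy can be attained without that search, for every joint distribution of bounded predictors and class labels. For any fixed model size $k$, a polynomial-time estimator matches every ensemble of $G$ accurate $k$-variable models to any fixed precision. It needs $G^{O(1)}p^{o(1)}$ observations, and the exponent of its running time depends on neither $k$ nor $G$. For a single model, it attains the risk of best subset selection at the rate $1/n$, up to a quasi-polylogarithmic factor. No eigenvalue condition is imposed and no model is assumed to be correct. The size of the coefficients enters only through its logarithm. We also show that no ensemble with a linear predictor has these properties.

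*Keywords:* Best subset selection; Boosting; Correlated predictors; Logistic ensembles; Oracle inequality.

## 1 Introduction

Gene expression studies measure many correlated variables on few subjects, and several small groups of genes may each predict the outcome well. Christidis, Van Aelst and Zamar (2021) exploit this by fitting several sparse logistic models jointly and averaging their linear predictors. They prove consistency for a global minimizer of a nonconvex criterion when the coefficient vector has a small $\ell_1$ norm. Their algorithm aims only at a coordinatewise minimizer.

This leaves a basic question. Can a feasible procedure predict as well as the best ensemble of sparse models, whatever the correlation between the variables? The question is difficult even for one model. Nearly collinear variables can carry a signal through the cancellation of very large coefficients, and then $\ell_1$ bounds say nothing. Nearly separable classes make the log-odds unbounded as well. Exhaustive search handles cancellation, but it visits about $p^k$ supports for one model and $p^{Gk}$ for an ensemble.

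We answer the question affirmatively when the members have bounded size and bounded average risk. The number of members, and hence the total number of variables in the ensemble, may grow as a power of the sample size. For growing $k$, the exponent of the running time can be made any fixed fraction of $k$.

Section 2 reviews earlier guarantees. Section 3 states the oracle inequalities, and Section 4 describes the estimator. Section 5 discusses the limitations. The proofs are in the Appendix.

## 2 Guarantees for High-Dimensional Classification

### 2.1 Sparse Methods

Complexity-penalized likelihood attains optimal rates for sparse logistic regression by exhaustive search. Fast rates for convex substitutes use compatibility or restricted eigenvalue conditions (van de Geer, 2008; Abramovich and Grinshtein, 2019).

The closest work on removing such conditions concerns linear regression. Kelner et al. (2023) propose to construct a dictionary in which every sparse predictor correlates with some element, and then to boost. They obtain efficient methods when the covariance has few outlying eigenvalues. For arbitrary covariance they improve on exhaustive search by a polynomial factor. Chandrasekaran, Meka and Stavropoulos (2025) treat arbitrary designs with a *random* support, by repeatedly subtracting a shared subspace from the variables. For arbitrary supports, they ask whether $o(p)$ observations and time $p^{o(k)}$ can suffice. We use both ideas. Theorem 2 answers the logistic form of that question.

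### 2.2 Ensemble Methods

With large coefficients, logistic estimators that remain inside the model cannot achieve fast rates (Hazan, Koren and Levy, 2014). Foster et al. (2018) show that averaging probabilities reduces the dependence on the coefficients to a logarithm. A direct sparse version of their method averages over all supports.

Our outer algorithm is logistic boosting (Friedman, Hastie and Tibshirani, 2000). Its stopping rule comes from multicalibration (Hébert-Johnson et al., 2018): continue until no test function correlates with the residuals. The new part is a small, computable family of tests that controls all sparse models and all their accurate ensembles. Its construction adapts spectral partitioning (Arora, Barak and Steurer, 2010; Steurer, 2010) and the removal of high-leverage observations (Dunagan and Vempala, 2004).

## 3 Oracle Inequalities for Logistic Ensembles

We observe $n\ge4$ independent copies of $(\mathbf x,y)\in[-M,M]^p\times\{0,1\}$, where $p,M\ge3$. The distribution is otherwise arbitrary. Write
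$$S(u)=\frac{e^u}{1+e^u},\qquad \mathcal L(u,y)=\log(1+e^u)-yu,\qquad \mathcal V(f)=\mathbb E\,\mathcal L(f(\mathbf x),y).$$
For $1\le k\le p$, let $\mathcal F_k$ consist of the functions $\beta_0+\mathbf x^T\boldsymbol\beta$ with at most $k$ nonzero slopes and all coefficients in $[-M,M]$.

An integer $1\le t\le k$ controls the running time, and $\gamma\in(0,1]$ controls the precision. Put
$$L=\frac{k\log(npM)}{\gamma},\qquad \Lambda_\gamma=\exp\{C_t(\log L)^t\}.$$
Throughout, $C$ denotes an absolute constant and $C_t$ a constant depending only on $t$. Running times count exact real operations, including elementary functions and symmetric eigendecompositions. Expectations include the estimator's randomization.

**Theorem 1.** *Given $k,t,G,\gamma$ and $M$, there is an estimator $\hat f$ whose value at any point is computable in time $(np^{\lceil k/t\rceil})^C$ and which satisfies, for every distribution,*
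$$\mathbb E\,\mathcal V(\hat f)\le\inf_{f_1,\dots,f_G\in\mathcal F_k}\left\{\mathcal V\Big(\frac1G\sum_{g=1}^Gf_g\Big)+\frac\gamma G\sum_{g=1}^G\mathcal V(f_g)\right\}+\frac{(G\Lambda_\gamma)^{7/\gamma}}n.$$

If the members are on average no worse than predicting probability $1/2$, the second term in braces is at most $\gamma\log2$. Take $t=k$, keep $k$ and $\gamma$ fixed, and suppose that $G\le p$ and $\log M$ is polylogarithmic in $p$. Then $G^{7/\gamma}p^{o(1)}$ observations give excess risk at most $\gamma$ relative to every such ensemble, in time $(np)^C$.

For one model, the term involving $\gamma$ can be removed.

**Theorem 2.** *Given $k,t$ and $M$, there is an estimator with the same running time which satisfies, for every distribution,*
$$\mathbb E\,\mathcal V(\hat f)\le\inf_{f\in\mathcal F_k}\mathcal V(f)+\frac{\Lambda_1}n.$$
*For fixed $k$, this gives excess risk $\exp\{C_k(\log\log(npM))^k\}/n$ in time $(np)^C$.*

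Christidis et al. (2021) ask whether another ensembling function could improve on the average of linear predictors. For these guarantees a change is necessary. The next statement is an elementary instance of the phenomenon studied by Hazan et al. (2014).

**Proposition 1.** *Let $M\ge8n$. For every estimator that outputs an affine function of $\mathbf x$, there is a distribution with $\mathbb E\,\mathcal V(\hat f)-\inf_{\mathcal F_1}\mathcal V\ge1/10$.*

## 4 Algorithm

Set
$$m=2\lfloor n/2\rfloor,\quad b=\lceil k/t\rceil,\quad N=tp^b,\quad K=2^t,\quad \varepsilon=2^{-15}K^{-4}\gamma,\quad A=(2mkM)^2.$$
For weights $w\in(0,1]^m$, equip $\mathbb R^m$ with the inner product $\langle u,v\rangle=\sum_iw_iu_iv_i$ and its norm $\|\cdot\|$. Write $w(O)=\sum_{i\in O}w_i$. Products and inequalities between vectors are coordinatewise.

The main construction uses no labels. Outside a light set of observations, it rewrites any sparse predictor so that the cancellation disappears.

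**Proposition 2.** *There is a number $1\le d\le\exp\{C_t(\log L)^t\}$, depending only on $n,p,k,t,M,\gamma$, with the following property. Given $w$, a scale $\omega>0$, and a list of at most $p^b$ subspaces of dimension at most $b+2$, a deterministic procedure computes in time $(dmN)^C$ three families, of total size at most $d^2N^3$:*

- *$\mathcal D$, consisting of vectors with $|\phi|\le1$ and $\|\phi\|^2\le\omega$;*
- *$\mathcal E$, consisting of vectors with $0\le\psi\le1$ and $\sum_iw_i\psi_i\le2\varepsilon\omega$;*
- *$\mathcal O$, consisting of sets of weight at most $d\omega$.*

*Let $h=u_1+\dots+u_t$, where each $u_i$ lies in a listed subspace and $\|u_i\|\le A$. Then there is a union $O$ of at most $K$ sets of $\mathcal O$ for which one of the following holds.*

*(i) $\|h\mathbf 1_{O^c}\|\le1/A$.*

*(ii) For some $\sigma>0$, we have $|h|\le K\sigma$ outside $O$, $\ \|h\mathbf 1_{O^c}\|^2\ge\sigma^2\omega/64$, and*
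$$\Big|h\mathbf 1_{O^c}-\sigma\sum_{\phi\in\mathcal D}\alpha_\phi\phi\Big|\le\sigma\sum_j\psi_j,\qquad\sum_\phi|\alpha_\phi|\le Kd,\tag{1}$$
*where the right-hand sum has at most $K^2$ terms, all in $\mathcal E$.*

**Tests.** For current log-odds $F\in[-\log m,\log m]^m$, put $q=S(F)$ and $w=q(1-q)$. For each set of $b$ variables, list the span of their columns, $\mathbf 1$ and $F$. Apply Proposition 2 and define
$$\mathcal T_0=\mathcal D\cup\{(1-2q)\psi:\psi\in\mathcal E\}\cup\{(1-2q)\mathbf 1_O/d:O\in\mathcal O\},$$
$$\mathcal T(F,\omega)=\{\pm\phi,\ \pm(1-2q)\phi^2:\phi\in\mathcal T_0\}.$$
Every test satisfies $|\phi|\le1$ and $\|\phi\|^2\le\omega$.

**Tuning.** For Theorem 1, let $J=\lceil2/\gamma\rceil$. For Theorem 2, let $G=J=\gamma=1$. Set
$$\Gamma=d/\varepsilon,\qquad B=18GKd\,(G\Gamma)^{J-1}\log(1+m),\qquad Q=\lceil20B\Gamma^2\rceil,$$
$$\tau=4Jd^2N^3+GJ+1,\quad\lambda=(Q\log_2(2m)+2)\log\tau+\log(2m),\quad\omega_*=10^4\lambda\Gamma^2.$$

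**Algorithm 1 (prediction at $\mathbf x$).**

1. Pair the first $m$ observations. By independent fair coins, put one member of each pair in $I_1$ and the other in $I_2$. Choose $i_0$ uniformly in $I_2$ and replace $\mathbf x_{i_0}$ by $\mathbf x$. Set $F=0$.
2. Run one stage for each $\omega=m,m/2,m/4,\dots$ with $\omega\ge\omega_*$. In that stage, put $\omega_j=(G\Gamma)^{j-1}\omega$ for $1\le j\le J$, and repeat the following at most $Q$ times.
   - Find the first $j$ for which the maximum of $\sum_{i\in I_1}(y_i-q_i)\phi_i$ over $\phi\in\mathcal T(F,\omega_j)$ exceeds $\omega_j/\Gamma$. If there is none, end the stage.
   - For a maximizing $\phi$, replace $F$ by $F+\phi/(6\Gamma)$, clipped to $[-\log m,\log m]$.
3. Return $\hat f(\mathbf x)=F_{i_0}$.

The labels in $I_2$ are never used. If any stage is run, then $t,d,J,Q\le\omega_*\le m$. The claimed running time therefore follows from Proposition 2.

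## 5 Discussion and Future Directions

Correlation, misspecification and large log-odds do not force a search over subsets when the goal is prediction. Theorem 1 also gives a computational reason to ask that each member of an ensemble be accurate. The members' risks bound the cancellation between them, so that they can be handled one at a time.

The results are theoretical, and the constants $C_t$ are very large. The estimator is recomputed for each new point and does not select variables. We have not analyzed rounding errors. We also do not prove that $\Lambda_1$ can be reduced to order $\log p$ for fixed $k$, or that the exponent $7/\gamma$ can be replaced by a constant. These are natural next questions.

## Appendix

Appendix A derives the risk bounds from Proposition 2 and proves Proposition 1. Appendix B proves Proposition 2.

## A Ensemble Risk

### A.1 Preliminaries

Place a new observation $(\mathbf x,y)$ at position $i_0$. The resulting array is i.i.d. and independent of the coins and of $i_0$. Hence the final vector $F$ satisfies
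$$\mathbb E\,\mathcal V(\hat f)=\frac2m\,\mathbb E\,e(F),\qquad\text{where }e(F)=\sum_{i\in I_2}\mathcal L(F_i,y_i).\tag{2}$$

Fix $f_1,\dots,f_G\in\mathcal F_k$, identify them with their vectors of values, and let $\bar f$ be their average. Condition on the array, so that only the coins are random. Write $\Sigma_a(v)=\sum_{i\in I_a}v_i$ and $r=y-q$. We use
$$|r|=2w+(1-2q)r,\qquad \mathcal L(F_i,y_i)\le2\log(1+m)\,|r_i|,\qquad w_i\ge\frac1{4m}.\tag{3}$$
For the middle inequality, note that the loss is $-\log(1-|r_i|)$ and is at most $\log(1+m)$. Then treat $|r_i|\le1/2$ and $|r_i|>1/2$ separately.

As in Bach (2010), the bound $|S''|\le S'$ gives $e^{-|u|}w_i\le S'(F_i+u)\le e^{|u|}w_i$. Integrating twice and using $e^{-u}+u-1\ge u^2/(2+u)$ for $u\ge0$, we obtain
$$\frac{w_iu^2}{2+|u|}\le\mathcal L(F_i+u,y_i)-\mathcal L(F_i,y_i)+r_iu\le\frac{e^{|u|}}2w_iu^2.\tag{4}$$

Each $h=f_g-F$ is a sum of $t$ vectors from listed subspaces, each of norm at most $\sqrt m(M+kM^2+\log m)\le A$. For each $F$, scale and $g$, fix a set $O$ supplied by Proposition 2.

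For a fixed vector $v$, Hoeffding's inequality gives
$$|\Sigma_1(v)-\Sigma_2(v)|\le2\Big(\lambda\sum_iv_i^2\Big)^{1/2}\tag{5}$$
with probability at least $1-2e^{-\lambda}$. The algorithm makes at most $Q\log_2(2m)$ decisions, each with at most $\tau$ options. Given the array, these decisions determine $F$ and all the tests.

For every possible history of decisions, apply (5) to $v=r\phi$ for each test and to $v=wh^2\mathbf 1_{O^c}$ for each member and scale. There are at most $\tau^{Q\log_2(2m)+2}$ such vectors. All these inequalities therefore hold with probability at least $1-1/m$. We work on this event in the next three lemmas.

**Lemma 1.** *If no test at scale $\omega\ge\omega_*$ exceeds its threshold, then $|\Sigma_2(r\phi)|\le2\omega/\Gamma$ for all tests at that scale. An update at scale $\omega$ decreases $e(F)$ by at least $\omega/(20\Gamma^2)$.*

*Proof.* Put $\xi=\omega/\Gamma$, $s_1=\max_\phi\Sigma_1(r\phi)$ and $s_*=\max_\phi\sum_ir_i\phi_i$. Both maxima are nonnegative. Each test is dominated in absolute value by some $\phi_0\in\mathcal T_0$, so (3) gives
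$$\sum_ir_i^2\phi_i^2\le\sum_i|r_i|\phi_{0,i}^2\le2\omega+s_*.$$
Thus all test discrepancies in (5) are at most
$$\Delta=2\sqrt{\lambda(2\omega+s_*)}\le\xi/20+s_*/10.$$
Since $s_*\le2s_1+\Delta$, we get $\Delta\le(\xi+4s_1)/18$. If $s_1\le\xi$, the first claim follows.

If $s_1>\xi$, the maximizing test has $\Sigma_2(r\phi)\ge\xi/2$. By (4), the unclipped update changes $e(F)$ by at most $-\omega/(12\Gamma^2)+\omega/(60\Gamma^2)$. Clipping adds at most $1/m$ per observation. Since $\omega/\Gamma^2\ge10^4$, the second claim follows. ∎

### A.2 Comparison with One Model

**Lemma 2.** *Suppose that no test at scale $\omega\ge\omega_*$ exceeds its threshold, and let $h=f_g-F$. There are a set $O$ and $\sigma>0$ such that*
$$\Sigma_2(|r|\mathbf 1_O)\le4Kd\omega,\qquad|h|\mathbf 1_{O^c}\le K\sigma,\qquad\sigma\omega\le\omega+1024K\,e(f_g),$$
$$\Sigma_2(rh\mathbf 1_{O^c})\le\omega+8K^2\varepsilon\sigma\omega,\qquad\sum_{i\in I_2\setminus O}\{\mathcal L(F_i,y_i)-\mathcal L(f_{g,i},y_i)\}\le\omega.$$

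*Proof.* By (3) and Lemma 1, every $O'\in\mathcal O$ satisfies $\Sigma_2(|r|\mathbf 1_{O'})\le4d\omega$, and every $\psi\in\mathcal E$ satisfies $\Sigma_2(|r|\psi)\le6\varepsilon\omega$. This proves the first inequality. In case (i) of Proposition 2, $|h|\le2\sqrt m/A\le1/m$ outside $O$, and the other inequalities hold with $\sigma=1$.

In case (ii), inequality (1) gives
$$\Sigma_2(rh\mathbf 1_{O^c})\le\sigma(2Kd\omega/\Gamma+6K^2\varepsilon\omega)\le8K^2\varepsilon\sigma\omega\le\frac{\sigma\omega}{1024K}.$$
Let $W=\|h\mathbf 1_{O^c}\|^2\ge\sigma^2\omega/64$. For $v=wh^2\mathbf 1_{O^c}$, the right side of (5) is at most $2K\sigma\sqrt{\lambda W}\le W/2$. Therefore $\Sigma_2(v)\ge W/4$. By (4), the last sum in the lemma is at most
$$\frac{\sigma\omega}{1024K}-\frac{\sigma^2\omega}{256(2+K\sigma)}.$$
This is at most $\omega$ if $\sigma<1$. If $\sigma\ge1$, it is at most $-\sigma\omega/(1024K)$, which also forces $e(f_g)\ge\sigma\omega/(1024K)$. ∎

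### A.3 Comparison with an Ensemble

Lemma 2 cannot simply be averaged over the members, because one member may be badly wrong on the exceptional set of another. The $J$ scales deal with this. Let $\bar e=G^{-1}\sum_ge(f_g)$. Define $e_*=e(f_1)$ for Theorem 2 and $e_*=e(\bar f)+\gamma\bar e$ for Theorem 1.

**Lemma 3.** *If stage $\omega$ ends because no test exceeds its threshold, then $e(F)\le e_*+B\omega$.*

*Proof.* For Theorem 2, Lemma 2 and (3) give $e(F)-e(f_1)\le\{8Kd\log(1+m)+1\}\omega\le B\omega$.

For Theorem 1, let $O_{gj}$ and $\sigma_{gj}$ come from Lemma 2 for $h_g=f_g-F$ at scale $\omega_j$. Put
$$Y_0=\emptyset,\qquad Y_j=I_2\cap\bigcup_{g\le G,\ l\le j}O_{gl}.$$
Then $\sum_{i\in Y_j}|r_i|\le8GKd\omega_j$. The sets $Y_j\setminus Y_{j-1}$ are disjoint, so some $j\le J$ satisfies
$$\frac1G\sum_g\sum_{i\in Y_j\setminus Y_{j-1}}\mathcal L(f_{g,i},y_i)\le\frac{\bar e}J\le\frac{\gamma\bar e}2.\tag{6}$$
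For this $j$, convexity and (3) give
$$e(F)-e(\bar f)\le16GKd\log(1+m)\,\omega_j+\frac1G\sum_g\Big\{\Sigma_2(rh_g\mathbf 1_{O_{gj}^c})-\sum_{i\in Y_j\setminus O_{gj}}r_ih_{g,i}\Big\}.$$

We split the last sum. On $Y_j\setminus Y_{j-1}$, convexity gives $-r_ih_{g,i}\le\mathcal L(f_{g,i},y_i)$, and (6) applies. The set $Y_{j-1}\setminus O_{gj}$ is empty if $j=1$. Otherwise it contributes at most
$$K\sigma_{gj}\cdot8GKd\,\omega_{j-1}=8K^2\varepsilon\sigma_{gj}\omega_j.$$
By Lemma 2, this contribution and the first term in braces together are at most
$$\omega_j+16K^2\varepsilon\sigma_{gj}\omega_j\le2\omega_j+\gamma e(f_g)/2.$$
Averaging over $g$ and using $\omega_j\le(G\Gamma)^{J-1}\omega$ completes the proof. ∎

### A.4 Proof of Theorems 1 and 2

We claim that $e(F)-e_*\le2B\omega$ at the start of stage $\omega$. This holds initially, since $e(0)\le m$. If the stage ends early, Lemma 3 gives $e(F)-e_*\le B\omega$. If it makes $Q$ updates, Lemma 1 gives the same bound. This proves the claim by induction.

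At termination, $e(F)-e_*\le2B\omega_*$. This also holds if no stage is run, because then $m<\omega_*$. Outside the event of Section A.1, $e(F)\le m\log(1+m)$. Hence
$$\mathbb E\,e(F)\le\mathbb E\,e_*+2B\omega_*+\log(1+m).$$
The remainder is at most $CB^2\Gamma^4\log(2m)\log\tau$. With a suitable $C_t$, three times this quantity is at most $\Lambda_1$ in Theorem 2, and at most $(G\Lambda_\gamma)^{2J+1}\le(G\Lambda_\gamma)^{7/\gamma}$ in Theorem 1. Apply (2), use $2/m\le3/n$, and take the infimum over the fixed comparators. ∎

### A.5 Proof of Proposition 1

Set all variables but one to zero. Let $P_0$ be uniform on the pairs $(1,1)$ and $(-1,0)$. Let $P_1$ mix $P_0$ with the uniform law on $(M,0)$ and $(-M,1)$, giving the latter weight $1/(2n)$. The best risks are at most $e^{-M}$ under $P_0$ and $\log2$ under $P_1$.

By convexity, an affine function with slope $\beta$ has risk at least $\log(1+e^{-\beta})$ under $P_0$ and at least $\beta M/(2n)$ under $P_1$. If $P_0^n(\hat\beta\le1)\ge1/2$, the expected excess under $P_0$ is at least $\frac12\log(1+e^{-1})-e^{-M}>1/10$. Otherwise
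$$P_1^n(\hat\beta>1)\ge\tfrac12\{1-1/(2n)\}^n\ge\tfrac14,$$
and the expected excess under $P_1$ is at least $M/(8n)-\log2>1/10$. ∎

## B Details of the Algorithm

A sum can be much smaller than its terms only if two terms are correlated. We move their common part into a low-dimensional space shared by many candidates. If correlation remains, the next lemma splits the candidates into much smaller groups while keeping the two terms together. Few such splits have to be tried.

### B.1 Covering Correlated Pairs

Put $\ell=\log_2(2N)$, $\theta=1/(4K)$ and $s=\lceil(4/\theta)\log(2\ell)\rceil$. In a finite probability space $(Z,\nu)$, an *$a$-packing* is a family of disjoint sets, each of measure at most $2^{-a}$. The random walk argument below follows Arora et al. (2010) and Steurer (2010).

**Lemma 4.** *Let $a_0\ge14$ be an integer, $0<\delta\le1$ and $D=2^{4a_0}(4/\delta)^{8s}$. Suppose that $\nu(z)\ge1/(2N)$ for all $z\in Z$. Let $B_z$ be linear maps into $\mathbb R^m$, from spaces of dimension at most $m$, with*
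$$\|B_z\|_{\rm HS}\le1,\qquad\Big\|\sum_z\nu(z)B_zB_z^*\Big\|_{\rm op}\le1/D.$$
*Join distinct $z,z'$ if $\|B_z^*B_{z'}\|_{\rm HS}\ge\delta$. In time polynomial in $N,m,s$ one can compute, for each integer $a\in[a_0,\ell]$, at most $128\ell^22^{\theta a}$ $a$-packings, such that every edge lies within a set of some packing.*

*Proof.* Take any nonempty subset of the edges. Let $\pi$ be uniform on its ordered pairs, let $\mu$ be the marginal of $\pi$, and ignore isolated vertices. We first find a nonempty set $X$ and an integer $a\ge a_0$ with
$$\nu(X)\le2^{-a},\qquad\pi(X\times X)\ge2^{-\theta a}\mu(X)/32.\tag{7}$$
Necessarily $a\le\ell$.

*Removing the leading directions.* Let $P$ project onto the eigenspaces of $\sum_z\mu(z)B_zB_z^*$ with eigenvalues above $D^{-1/2}$. Its rank is at most $D^{1/2}$. By Markov's inequality, the set $X_0=\{z:\|PB_z\|_{\rm HS}\ge\delta/2\}$ has
$$\nu(X_0)\le4\delta^{-2}D^{-1/2}\le2^{-a_0}.$$
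If $\pi(X_0\times X_0)\ge1/2$, then (7) holds with $X=X_0$ and $a=a_0$.

Otherwise, the kernel $H(z,z')=\|B_z^*(I-P)B_{z'}\|_{\rm HS}^2$ is at least $\delta^2/4$ on half of the edges. Let $Z_1=\{z:\mu(z)\ge\nu(z)/8\}$. At least three quarters of the edges lie in $Z_1$.

*Counting eigenvalues.* On $L^2(Z_1,\mu)$, the kernel $H$ defines a positive semidefinite operator of trace at most 1. Its entries are nonnegative and its row integrals are at most $D^{-1/2}$, so its operator norm is at most $D^{-1/2}$. Define
$$\mathsf Tv(z)=\sum_{z'\in Z_1}\frac{\pi(z,z')}{\mu(z)}v(z').$$
This operator is self-adjoint, preserves positivity, and contracts both $L^1$ and $L^2$. Hölder's inequality for Schatten norms gives
$$\delta^2/16\le\operatorname{tr}(\mathsf TH)\le(\operatorname{tr}\mathsf T^{2s})^{1/(2s)}D^{-1/(4s)}.$$
Thus $\operatorname{tr}\mathsf T^{2s}\ge2^{2a_0}$. Since $\operatorname{tr}\mathsf T^{2s}=\sum_z\mu(z)\|\mathsf T^s\mathbf 1_z/\mu(z)\|_2^2$, there is a vertex $z$ for which $v_j=\mathsf T^j\mathbf 1_z/\mu(z)$ and $x_j=\log_2\|v_j\|_2^2$ satisfy
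$$2\ell\ge x_0\ge x_1\ge\dots\ge x_s\ge2a_0.$$
As $2\ell(1-\theta/4)^s\le1$, some $j<s$ has $x_{j+1}\ge(1-\theta/4)x_j$.

*Taking a level set.* Put $W=2^{x_j}$, $\zeta=W^{-\theta/4}$ and $v=v_j+v_{j+1}$. Then
$$\|v\|_1\le2,\qquad\|v\|_2^2\le4W,\qquad\langle v,\mathsf Tv\rangle_\mu\ge2\|v_{j+1}\|_2^2\ge2\zeta W.$$
Let $\tilde v=(v-\zeta W/4)_+$, extended by zero outside $Z_1$. Its support has $\mu$-measure at most $8/(\zeta W)$. The inequality $(x-c)_+(y-c)_+\ge xy-cx-cy$ for $x,y,c\ge0$ gives $\mathbb E_\pi\tilde v(z)\tilde v(z')\ge\zeta W$. By Cauchy–Schwarz,
$$\mathbb E_\pi\min\{\tilde v(z)^2,\tilde v(z')^2\}\ge\frac{(\zeta W)^2}{8W}\ge\frac{\zeta^2}{32}\|\tilde v\|_2^2.$$
Integrating over the levels of $\tilde v^2$ gives a nonempty level set $X\subset Z_1$ with $\pi(X\times X)\ge\zeta^2\mu(X)/32$ and $\nu(X)\le64/(\zeta W)$. Since $x_j\ge28$, this proves (7) with $a=\lceil x_j/2\rceil$. All candidates for $X$ can be examined in polynomial time.

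*Covering the edges.* Apply (7) to the uncovered edges, delete the vertices of $X$ from a working copy of the graph, and repeat until the copy has no edges. Each $X$ contains at least a fraction $2^{-\theta a}/64$ of the edges deleted with it. Some value of $a$ accounts for a fraction at least $1/\ell$ of all deletions. Its sets form an $a$-packing covering a fraction at least $2^{-\theta a}/(64\ell)$ of the uncovered edges. Record this packing and start again. There are at most $4^\ell$ edges, so each $a$ is used at most $128\ell^22^{\theta a}$ times. ∎

### B.2 Construction of the Dictionary

**Parameters.** Define
$$c=2(4K^24^{K^2}+1)/\varepsilon^2,\qquad c_l=c^{2^{t-l}}\ \ (1\le l\le t),\qquad R=\lceil Kc_1\log(K^3c_1A^4)\rceil.$$
Let $a_0$ be the least integer with $a_0\ge14$ and $2^{\theta a_0}\ge256K^2R\ell^3$. Put $\rho_1=1$ and $d_1=6K^2R(b+2)\ell/\varepsilon$. For $2\le l\le t$, put
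$$\rho_l=(d_{l-1}/\varepsilon)^2,\qquad\kappa_l=2d_{l-1}\rho_l,\qquad\delta_l=\varepsilon/\kappa_l,$$
$$D_l=2^{4a_0}(4/\delta_l)^{8s},\qquad d_l=2(RK^2)^2D_l\kappa_l.$$
Each of $\log d_1$, $s$ and $a_0$ is at most $C_t\log L$. Hence $\log d_l\le C_t\log L\,\log d_{l-1}$, and $d=d_t$ obeys the required bound.

**State.** An *item* is a pair $(i,E)$, where $1\le i\le t$ and $E$ is an entry of the list of subspaces. For each nonempty $T\subset\{1,\dots,t\}$, we maintain a partition $\mathcal P_T$ of the items with $i\in T$. Its cells have *level* $|T|$. Cells of different partitions count as different objects. The partitions are nested: if $T\subset U$, every $T$-cell lies in one $U$-cell.

Each cell $z$ carries a subspace $E_z$, with orthogonal projector $\Pi_z$, and a set $O_z$ of observations. Initially, level-one cells are single items and carry their listed subspaces. Every other partition has one cell, carrying the zero subspace. All sets $O_z$ are empty.

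For incomparable $T,T'$, put $U=T\cup T'$ and $l=|U|$. The *children* of a $U$-cell $z_0$ are the $T$-cells and $T'$-cells within it. Give them probabilities $\nu(z)$ proportional to their numbers of items. Then $\nu(z)\ge1/(2N)$.

**Rounds.** We run $R$ rounds, each with three phases.

*Phase 1: moving shared directions.* Take one step for each unordered pair of distinct index sets.

- If the pair is $T\subsetneq U$, replace $E_z$ by $(I-\Pi_{z_0})E_z$ for each $T$-cell $z$, where $z_0$ is the $U$-cell containing it.
- If the pair is incomparable, do the following in each $U$-cell $z_0$. Let $P$ project onto the eigenspaces of $\sum_z\nu(z)\Pi_z/d_{l-1}$ with eigenvalues above $1/D_l$. Define
$$B_z=(I-P)\Pi_z/\sqrt{d_{l-1}}.\tag{8}$$
Then add the range of $P$ to $E_{z_0}$, and replace each child's $E_z$ by $(I-P)E_z$.

*Phase 2: marking observations.* For each cell, choose an orthonormal basis $(e_j)$ of $E_z$ and let $\eta_z=\sum_je_j^2$. Thus $\sum_iw_i\eta_z(i)=\dim E_z$. If $z$ has level $l$, add $\{\eta_z>1/(\rho_l\omega)\}$ to $O_z$.

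Next take one step for each incomparable pair, in increasing order of $l=|U|$. For the children of each $U$-cell $z_0$, define
$$Y_z=O_z\cup\{\eta_z>1/(\rho_l\omega)\},\qquad Y=\{i:\nu\{z:i\in Y_z\}>1/D_l\},$$
$$B_z=\mathbf 1_{Y_z\setminus Y}/\sqrt{\kappa_l\omega}.\tag{9}$$
Then add $Y$ to $O_{z_0}$.

*Phase 3: recording and truncating.* For a $T$-cell $z$, let $\bar O_z$ be the union of $O_{z_0}$ over the $U$-cells $z_0$ containing it, for all $U\supseteq T$.

- Record $O_z$ in $\mathcal O$.
- Record each $\sqrt\omega\,e_j\mathbf 1_{\bar O_z^c}$ in $\mathcal D$.
- For each ordered pair of cells, record $\psi_{zz'}=\sqrt{\omega\eta_z}\,\mathbf 1_{O_{z'}\setminus\bar O_z}$ in $\mathcal E$ if its weighted sum is at most $2\varepsilon\omega$.

Finally, replace each $E_z$ by $\{u\mathbf 1_{\bar O_z^c}:u\in E_z\}$.

**Size bounds.** We show by induction on $l$ that a level-$l$ cell always satisfies
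$$\dim E_z\le d_l,\qquad w(O_z)\le d_l\omega.\tag{10}$$
At level one, the dimension is at most $b+2$ and the weight is at most $R(b+2)\omega$. At level $l\ge2$, the induction hypothesis gives $\operatorname{rank}P\le D_l$, $w(Y_z)\le\kappa_l\omega$ and $w(Y)\le D_l\kappa_l\omega$. The dimension is therefore at most $RK^2D_l$. The weight is at most $(R^2K^2D_l\rho_l+RK^2D_l\kappa_l)\omega$. This proves (10). Since $\omega\eta_z\le1$ outside $O_z$, the recorded objects satisfy the bounds in Proposition 2.

Both (8) and (9) satisfy the hypotheses of Lemma 4 with $D=D_l$ and $\delta=\delta_l$. For (8), this follows from the choice of $P$. For (9), Cauchy–Schwarz gives
$$\sum_z\nu(z)\langle B_z,v\rangle^2\le\sum_z\nu(z)\|v\mathbf 1_{Y_z\setminus Y}\|^2\le\|v\|^2/D_l.$$

**Splits.** Before a step for an incomparable pair changes the state, we may perform a *split* with parameters $(a,j)$. In each $U$-cell, take the $j$th $a$-packing supplied by Lemma 4, or the empty packing if there is none. Its sets, together with the set of remaining children, divide the children into classes. Give an item $(i,E)$ the class of its $T$-cell if $i\in T$, and that of its $T'$-cell otherwise.

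Cut every cell of every $\mathcal P_V$ with $V\subseteq U$ according to these classes. The pieces inherit the data of the old cell. This preserves nesting and the size bounds. The step then starts again.

A *schedule* is a chronological list of splits, each specified by a step, $a$ and $j$, with $\sum a\le2K\log_2N$. We run the procedure for every schedule and pool the recorded objects.

To count schedules, give a split the weight $2^{-2\theta a}$. There are at most $K^2R$ steps, so the total weight of all possible splits is at most
$$K^2R\cdot\ell\cdot128\ell^22^{-\theta a_0}\le1/2.$$
The product weights of all finite lists thus sum to at most 2. Each schedule has weight at least $N^{-4\theta K}=1/N$. There are therefore at most $2N$ schedules. Each has $R$ rounds and at most $KN$ cells at a time. The output size is at most $6RK^2dN^3\le d^2N^3$, and the running time is $(dmN)^C$.

### B.3 Proof of Proposition 2

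Fix $h=u_1+\dots+u_t$. For each $i$, distinguish an item $(i,E)$ with $u_i\in E$.

**Choosing the schedule.** We keep the distinguished items with indices in $T$ in a single cell $z_T$. Whenever $z_T$ and $z_{T'}$ are joined in the graph of the current step, split by a packing having a set that contains both. The distinguished items remain together in every partition.

The children of $z_U$ contain at most $2|z_U|$ items in total, so the split reduces $|z_U|$ by a factor at least $2^{a-1}$. For each $U$, its splits therefore satisfy $\sum(a-1)\le\log_2N$. Hence this rule defines a schedule. Under it, $z_T$ and $z_{T'}$ are not joined when their step is carried out.

**Following the terms.** Start with $u_{\{i\}}=u_i$ and all other $u_T=0$. When Phase 1 projects $E_{z_T}$, apply the same projection to $u_T$ and add the removed part to $u_U$. Call this a *transfer*. In Phase 3, truncate $u_T$ together with its subspace. At all times,
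$$u_T\in E_{z_T},\qquad h=\sum_Tu_T\ \text{ outside }\ O=\bigcup_TO_{z_T}.\tag{11}$$
Immediately after the Phase 1 step for a pair $T,T'$,
$$|\langle u_T,u_{T'}\rangle|\le\varepsilon\|u_T^{\rm old}\|\,\|u_{T'}^{\rm old}\|.\tag{12}$$
For nested pairs the left side is zero. For incomparable pairs, the absence of an edge gives $\|\Pi_{z_T}(I-P)\Pi_{z_{T'}}\|_{\rm HS}\le d_{l-1}\delta_l\le\varepsilon$.

**Overlap with exceptional sets.** In every round, each $\psi=\psi_{z_Tz_{T'}}$ is recorded in $\mathcal E$. There are three cases.

- If $T\subseteq T'$, then $\psi=0$.
- If $T'\subsetneq T$ and $l=|T|$, then $\psi\le\rho_l^{-1/2}=\varepsilon/d_{l-1}$. Its support has weight at most $d_{l-1}\omega$, so its weighted sum is at most $\varepsilon\omega$.
- If the pair is incomparable and $l=|T\cup T'|$, the same calculation bounds the contribution outside $Y_{z_T}$ by $\varepsilon\omega$. The set $O_{z_{T'}}$ does not grow after this pair's Phase 2 step within the round, and $Y\subset\bar O_{z_T}$. So the rest of the support lies in $(Y_{z_T}\cap Y_{z_{T'}})\setminus Y$. This set has weight at most $\varepsilon\omega$, because (9) gives no edge. Since $\psi\le1$, the total is at most $2\varepsilon\omega$.

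**Progress.** Let $\mu=\max_T\|u_T\|$ at the start of a round. Call the round *quiet* if $\mu>0$ and every transferred or deleted vector has norm at most $\varepsilon\mu$. Consider the potential
$$\Phi=\sum_Tc_{|T|}\|u_T\|^2.$$
A round has at most $K^2$ transfers, so all norms remain at most $2^{K^2}\mu$. We have $c_{l+1}^2=c_l$ and $c_{l+1}\le c_l/4$. Transferring a vector $x$ from level $l$ therefore changes $\Phi$ by at most
$$-c_l\|x\|^2+c_{l+1}\big(2\cdot2^{K^2}\mu\|x\|+\|x\|^2\big)\le-\frac c2\|x\|^2+4\cdot4^{K^2}\mu^2.$$
Deleting a vector $x$ in Phase 3 changes $\Phi$ by at most $-c\|x\|^2$. By the choice of $c$, a round that is not quiet decreases $\Phi$ by at least $\mu^2\ge\Phi/(Kc_1)$.

Initially $\Phi\le Kc_1A^2$. If no round is quiet, the final potential is at most $1/(KA)^2$, and (11) gives case (i).

**A quiet round.** Suppose that some round is quiet, and consider the state at its end. During the round, each $u_T$ moves a total distance at most $2K^2\varepsilon\mu\le\mu/2$. All norms thus stay below $2\mu$, and one final norm is at least $\mu/2$. By (12), the final inner product between any two distinct terms is at most $12K^2\varepsilon\mu^2$ in absolute value. Hence
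$$\Big\|\sum_Tu_T\Big\|^2\ge\mu^2/4-12K^4\varepsilon\mu^2\ge\mu^2/9.$$

Set $\sigma=2\mu/\sqrt\omega$. Expand each $u_T$, before truncation, in the basis chosen in Phase 2. After truncation, $u_T/\sigma$ is a combination of vectors in $\mathcal D$ whose coefficients have absolute sum at most $\sqrt d$. Moreover,
$$|u_T|\le\sigma\sqrt{\omega\eta_{z_T}}\,\mathbf 1_{\bar O_{z_T}^c}\le\sigma,\qquad|u_T|\mathbf 1_O\le\sigma\max_{T'}\psi_{z_Tz_{T'}}.$$
By (11), $h\mathbf 1_{O^c}=\sum_Tu_T-\sum_Tu_T\mathbf 1_O$. This gives (1) and the bound $|h|\le K\sigma$ outside $O$.

Finally, $\|u_T\mathbf 1_O\|^2\le2K\varepsilon\sigma^2\omega=8K\varepsilon\mu^2$, so
$$\|h\mathbf 1_{O^c}\|\ge\mu/3-K\sqrt{8K\varepsilon}\,\mu\ge\mu/4=\sigma\sqrt\omega/8.$$
This is case (ii). ∎
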